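\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cS{\mathcal S}
\def\cX{\mathcal X}
\def\eps{\varepsilon}
\def\d{\partial}
\def\tr{{\rm tr}}
\numberwithin{equation}{section}

\begin{document}

\title{Gravitational collapse near every regular spherical scalar wave in anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Simulations of a self-gravitating massless scalar field with negative cosmological constant suggest that boson stars and time-periodic solutions are surrounded by islands of stability. We prove that, in spherical symmetry, there is no such island in a scale-invariant topology. Any solution, however large, which is regular up to a time $T\geq 2\pi$ can be made to form a trapped sphere by a perturbation of size at most $CT^{-1/2}$, where $C$ is universal. In particular, globally regular solutions are nowhere dense.
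\end{abstract}

\section{Physical background}

A negative cosmological constant confines radiation. Waves reach infinity in finite time and are reflected back, so that a weak self-interaction can act again and again. We ask whether an open set of confined waves can avoid gravitational collapse forever.

\subsection{Scalar waves in anti-de Sitter space}

We consider, in dimension $3+1$, the system
$$ {\rm Ric}(g)+3g=2\,d\phi\otimes d\phi,\qquad \Box_g\phi=0 .$$
The field takes values in $\R^p$, so complex fields are included, and it vanishes at infinity. As in \cite{BR}, we write a spherically symmetric metric as
$$ g=\frac1{\cos^2x}\Big(\frac{-c^2dt^2+dx^2}{A}+\sin^2x\;g_{S^2}\Big),\qquad 0\le x<\frac\pi2 .$$
Here $t$ is the proper time at the centre $x=0$, and $r=\tan x$ is the area radius. Set
$$U=(a,b)=\tan x\,\Big(\phi_x,\frac{\phi_t}c\Big),\qquad q=\frac1{\sin x\cos x},\qquad w=\frac{\sin x}{\cos^3x}.$$
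The equations of \cite{BR} become
\begin{equation}\label{sys}
a_t=(\d_x-q)(cb),\qquad b_t=(\d_x+q)(ca),
\end{equation}
\begin{equation}\label{cons}
\sigma=\int_0^x\frac{|U|^2}{w},\qquad c=\frac1w\int_0^xe^\sigma w',\qquad A=ce^{-\sigma}.
\end{equation}
Hence $1\le c\le e^\sigma$ and $c(t,0)=1$. An integration by parts gives
\begin{equation}\label{cx}
c_x=hE,\qquad h=\frac{w'}{w^2}=(1+2\sin^2x)\cot^2x,\qquad E=\int_0^xe^\sigma|U|^2 .
\end{equation}
The Hawking mass $m=\frac12w(1-A)\ge0$ satisfies
\begin{equation}\label{mass}
m_x=\tfrac12A|U|^2,\qquad m_t=Ac\;a\cdot b .
\end{equation}
A sphere is \emph{trapped} if $r$ decreases along both future null directions normal to it. It cannot send a signal to infinity. Since $A>0$, there are no trapped spheres in the region covered by $(t,x)$.

\subsection{Turbulent collapse and islands of stability}

$\bullet$ Dafermos and Holzegel \cite{DH} conjectured that anti-de Sitter space (AdS), which is the solution $U=0$, is unstable; see also \cite{An}. Bizo\'n and Rostworowski \cite{BR} observed numerically that data of size $\eps$ for \eqref{sys} collapse after a time of order $\eps^{-2}$. They related this to the resonant spectrum of AdS.

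\medskip\noindent
$\bullet$ Around other solutions the spectrum is no longer fully resonant. On this ground, Dias, Horowitz, Marolf and Santos \cite{DHMS} argued that boson stars and similar solutions are nonlinearly stable, and called their neighbourhoods \emph{islands of stability}. For \eqref{sys}, this picture is supported by simulations of boson stars \cite{BLL} and of time-periodic solutions \cite{MR}.

\subsection{Rigorous results}

Moschidis proved the instability of AdS, in a scale-invariant norm, for null dust with an inner mirror \cite{M1} and for massless Vlasov matter \cite{M2}. He has also announced in lectures a version for a scalar field of conformal mass. These results concern perturbations of AdS itself. For a model quasilinear wave equation on a fixed Schwarzschild--AdS background, weak turbulence is established in \cite{KM}. The local theory of self-gravitating scalar fields near infinity is developed in \cite{HS}, and their mode couplings are studied in \cite{CS}. We know of no earlier result producing collapse near an arbitrary regular solution.

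Our proof uses two existing ideas. The first, due to Moschidis \cite{M1,M2}, is to use a hierarchy of weak beams of very different widths which focus one another; a heuristic study of the focusing of thin shells is found in \cite{DFLY}. The second, due to Christodoulou \cite{C91,C99}, is that a large blue-shift turns a small perturbation into a trapped sphere. The point of this paper is that the focusing can be carried out on top of any solution, with constants that do not depend on it.

\section{The mathematical scenario for the formation of trapped spheres}

\subsection{Light rays and compression factors}

We extend $c$ to an even $\pi$-periodic function of $y\in\R$. Radial light rays, with their reflections at the centre and at infinity, unfold into the trajectories of
$$\d_tX_t(y)=-c(t,X_t(y)),\qquad X_0(y)=y .$$
The radius $x$ is the distance from $X_t(y)$ to $\pi\Z$. For the solutions considered below, $c$ and $c_y$ are continuous.

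For $0<y<\pi$, let $t_1(y)<t_2(y)<\dots$ be the times at which the ray crosses the centre. As $c\ge1$, we have $t_k<k\pi$. The \emph{compression factors} of the ray are
\begin{equation}\label{G}
G_k=\frac1{(\d_yX_{t})(y)}\Big|_{t=t_k}=\exp\int_0^{t_k}c_y(t,X_t(y))\,dt .
\end{equation}
The next lemma is the only global information that we need about the unperturbed solution.

\begin{Lem}\label{average}
If a solution exists on $[0,n\pi]$, there is a ray, issued from some $y_0\in(0,\pi)\setminus\{\pi/2\}$, for which $\sum_{k\le n}G_k^2\ge n/2$.
\end{Lem}

\begin{proof}
Since $c=1$ at the centre, $t_k'(y)=1/G_k(y)$. Thus $\int_0^\pi dy/G_k$ is the time between two consecutive crossings of the ray issued from the centre, which is at most $\pi$. By Jensen's inequality, $\int_0^\pi G_k^2\,dy\ge\pi$. We then sum over $k$.
\end{proof}

\subsection{Weak shells as amplifiers}

This paragraph is heuristic. Add to the data a very thin shell of amplitude $\kappa$, travelling just ahead of the ray. It reaches the centre for the $k$-th time with amplitude $\kappa G_k$. As long as $\kappa^2\sum G_k^2$ is small, its own gravity hardly deforms it.

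Near the centre, \eqref{cx} reads $c_x\approx2m/x^2$. The ray has the shell between itself and the centre on its way in, but not on its way out. By \eqref{G}, it gains an extra compression of order $\kappa^2G_k^2$ at the $k$-th crossing. This happens at a scale where the background is flat, so the constants are universal.

We then regard the perturbed solution as a new background, and add a much thinner shell. Each step multiplies $\sum G_k^2$ by a fixed factor, so the amplitudes decrease geometrically. Late crossings gain more than early ones, and eventually one crossing dominates the sum. A last shell can then be weak at all earlier crossings, and strong enough at this one to collapse.

\section{Main results}

The phase space is $H=H^1_0((0,\pi/2);\R^{2p})$. It contains the smooth data with the usual fall-off $\phi\sim r^{-3}$. We write $\|\cdot\|_s$ for the $L^s$ norm, and we equip $H$ with the norm
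\begin{equation}\label{star}
\|U\|_*=\inf\Big\{\sum_j\|U_j\|_2^{1/2}\|U_j'\|_2^{1/2}\ :\ U=\sum_jU_j\ \hbox{(finite sum)},\ U_j\in H\Big\}.
\end{equation}
This is a Besov norm of type $B^{1/2}_{2,1}$. It controls $\|U\|_\infty$, and it is invariant under the scaling of the equations at the centre. The Cauchy problem is stable in this norm.

\begin{Prop}\label{cauchy}
Each $U_0\in H$ generates a unique maximal solution $U\in C([0,T(U_0));H^1_0)$ of \eqref{sys}--\eqref{cons}. For the norm $\|\cdot\|_*$, the function $T$ is lower semicontinuous and $U_0\mapsto U(t)$ is continuous. Moreover $T(U_0)\ge C^{-1}\|U_0\|_*^{-2}$ when $\|U_0\|_*$ is small.
\end{Prop}

\begin{Def}
The datum $U_0$ is \emph{globally regular} if $T(U_0)=\infty$. It \emph{collapses before time $T$} if $T(U_0)<\infty$ and if, for some $t<\min(T,T(U_0))$, the data on the slice of time $t$ have a future Cauchy development containing a trapped sphere.
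\end{Def}

\begin{Thm}\label{main}
There is a universal constant $C$ with the following property. Let $U_0\in H$ and let $n\ge1$ be an integer such that $T(U_0)>n\pi$. Then there exists $U_1\in C_c^\infty((0,\pi/2);\R^{2p})$ with
$$\|U_1\|_*+\|U_1'\|_{1}\le\frac C{\sqrt n}$$
such that all data in some $\|\cdot\|_*$-neighbourhood of $U_0+U_1$ collapse before time $n\pi$. The support of $U_1$ can be taken in an arbitrarily short interval.
\end{Thm}

No smallness, stationarity or spectral assumption is made on $U_0$. The exponent is optimal, by Proposition \ref{cauchy} near $U_0=0$. Letting $n\to\infty$, we obtain:

\begin{Cor}\label{cor}
Every neighbourhood of a globally regular datum contains a nonempty open set of collapsing data. The globally regular data are therefore nowhere dense in $(H,\|\cdot\|_*)$. In particular, all boson stars and all time-periodic solutions of \eqref{sys}--\eqref{cons} are unstable in this norm.
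\end{Cor}

\begin{Rmk}
The perturbations are also small in total variation, the scale-invariant norm used by Christodoulou \cite{C93} in the asymptotically flat case. We make no smallness claim in Sobolev norms above the scaling.
\end{Rmk}

From now on $C$ denotes universal constants, and $C_M$ constants which depend on $M$.

\section{Reduction to a transport equation}

We remove the singular coefficient $q$ from \eqref{sys}, in the spirit of the transport formulation of \cite{C86}.

\subsection{Unfolding}

Let $\cH$ be the space of $R\in H^1_{\rm loc}(\R;\R^p)$ such that $R(y+\pi)=-R(y)$. Norms are taken over one period, so that $\|R\|_2\le\|R\|_\cH:=\|R_y\|_2$. We define $\|R\|_*$ as in \eqref{star}. A linear map of norm at most $K$ on both $L^2$ and $\cH$ has norm at most $K$ for $\|\cdot\|_*$.

Let $\alpha,\beta$ be the even and odd parts of $R$, restricted to $[0,\pi/2]$. Then $\alpha(\pi/2)=\beta(0)=0$. Set $\hat\alpha=\int_0^x\alpha$ and $\hat\beta=\int_x^{\pi/2}\beta$, and define $\cS R=(a,b)$ by
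$$a=\alpha-\hat\alpha\cot x=\sin x\Big(\frac{\hat\alpha}{\sin x}\Big)',\qquad
b=\beta-\hat\beta\tan x=-\cos x\Big(\frac{\hat\beta}{\cos x}\Big)' .$$
By Hardy's inequalities, $\cS$ is bounded on $L^2$, $L^4$ and $L^\infty$, and from $\cH$ to $H^1_0$. It has a right inverse, bounded on $L^2$ and from $H^1_0$ to $\cH$:
$$\alpha=a-\cos x\int_x^{\pi/2}\frac a{\sin},\qquad \beta=b-\sin x\int_0^x\frac b{\cos}.$$
Direct computation gives
\begin{equation}\label{inter}
\cS(R_y)=(\beta'-\beta\cot x,\ \alpha'+\alpha\tan x)=\big((\d_x-q)b,\ (\d_x+q)a\big).
\end{equation}

Given a coefficient $c$, put
$$F_1=\int_x^{\pi/2}\frac{c_x\hat\alpha}{\sin},\qquad F_2=\int_0^x\frac{c_x\hat\beta}{\cos}.$$
Let $\tilde R$ have even part $c\alpha+F_1\cos x$ and odd part $c\beta-F_2\sin x$. The corresponding primitives are $c\hat\alpha+F_1\sin x$ and $c\hat\beta-F_2\cos x$, whence $\cS\tilde R=c\,\cS R$. By \eqref{inter}, $U=\cS R$ solves \eqref{sys} as soon as $R_t=\tilde R_y$. This equation reads
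\begin{equation}\label{tr}
R_t=cR_y+P_cR,
\end{equation}
where $P_cR$ has even part $c_xb-F_2\cos x$ and odd part $c_xa-F_1\sin x$. By a \emph{solution} we now mean a solution of \eqref{tr}, with $c$ computed from $U=\cS R$ by \eqref{cons}.

\subsection{Linear estimates}

We measure the coefficient by
$$\ell(c)=\|c_x\|_\infty+\|x^{1/2}c_{xx}\|_{L^2(0,\pi/2)},\qquad \cL=\int_I\ell(c)\,dt ,$$
where $I=[t_0,t_0']$ is the time interval under consideration. Let $\cM$ be the uncentred Hardy--Littlewood maximal operator.

\begin{Lem}
At the points $y=\pm x$ we have
\begin{equation}\label{K}
|P_cR-c_yR|\le|c_x|\big(|\hat\alpha|\cot x+|\hat\beta|\tan x\big)+C\|c_x\|_\infty\|R\|_1 .
\end{equation}
Furthermore,
\begin{equation}\label{P}
|P_cR|\le C\|c_x\|_\infty\cM R,\qquad \|P_cR\|_\cH\le C\ell(c)\|R\|_\cH,
\end{equation}
\begin{equation}\label{Pdiff}
\|cR_y+P_cR\|_2\le C(\|c\|_\infty+\|xc_x\|_\infty)\|R\|_\cH .
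\end{equation}
\end{Lem}

\begin{proof}
The functions $\sin x\int_x^{\pi/2}1/\sin$ and $\cos x\int_0^x1/\cos$ are bounded, which gives \eqref{K}. The quantities $|\hat\alpha|\cot x$ and $|\hat\beta|\tan x$ are at most the averages of $|R|$ on $[-x,x]$ and on $[x,\pi-x]$. This gives the first part of \eqref{P}.

For the second part, we use $|U|\le x^{1/2}\|U_x\|_2$ to bound $c_{xx}U$. We also note that the even part of $P_cR$ vanishes at $\pi/2$ and its odd part at $0$.

Finally, $\|U/x\|_2\le2\|U_x\|_2$. Since $\hat\alpha/\sin x$ and $\hat\beta/\cos x$ are in $H^1$, an integration by parts bounds $F_1,F_2$ by $C\|c\|_\infty\|R\|_\cH$. This proves \eqref{Pdiff}.
\end{proof}

The strength of the field near the centre is measured by the seminorms
$$N(R)=\|x^{-3/4}\cS R\|_4,\qquad \|R\|_\cX=\|N(R)\|_{L^2(I)}+\sup_I\|x^{-1/2}\cS R\|_2 .$$
From $\int|U|^2/x\le\|U\|_2\|U/x\|_2$ and $|U|^2\le x\|U_x\|_2^2$ we get
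\begin{equation}\label{emb}
\|R\|_\infty+\|x^{-1/2}\cS R\|_2\le C\|R\|_*,\qquad \|R\|_*+N(R)\le C\|R\|_\cH .
\end{equation}
If $V$ vanishes on $[-d,d]$ with $d\le1$, then $|\cS V|\le Cx\|V\|_1$ on $(0,d)$. Therefore
\begin{equation}\label{far}
N(V)\le Cd^{-3/4}\|V\|_4,\qquad \|x^{-1/2}\cS V\|_2\le Cd^{-1/2}\|V\|_2 .
\end{equation}

For a function $V$ given at some initial time, $V^\tr(t)$ denotes the solution of $\d_tV^\tr=c\,\d_yV^\tr$ with this datum. It is constant along the rays.

\begin{Lem}\label{linear}
Let $c\ge1$ be given, with $c(t,0)=1$, $|I|\le1$ and $\cL\le1$. The solution of the linear equation \eqref{tr} with datum $R_0$ satisfies, in each of the norms $\|\cdot\|_2$, $\|\cdot\|_\cH$, $\|\cdot\|_*$,
$$\|R(t)\|\le e^{C\cL}\|R_0\|,\qquad \|R(t)-R_0^\tr(t)\|\le C\cL\|R_0\| .$$
Moreover $\|R\|_\cX\le C\|R_0\|_*$ and $\|R-R_0^\tr\|_\cX\le C\cL\|R_0\|_*$.
\end{Lem}

\begin{proof}
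The Jacobian of the flow lies in $[e^{-\cL},e^\cL]$. The first two bounds thus follow from \eqref{P}, Duhamel's formula and Gronwall's lemma. By the same formula and \eqref{emb}, it remains to prove that
$$\int_IN(R_0^\tr)^2dt\le Cs_0s_1,\qquad s_0=\|R_0\|_2,\quad s_1=\|R_0\|_\cH .$$

A ray has speed at least $1$ and travels a distance at most $1+\pi\cL/2$. It therefore spends a time at most $C\rho$ within distance $\rho$ of the centre. For $U=\cS R$, Hardy's inequality gives, with $j=0,1$,
$$\|\d_x^jU\|_{L^2(0,\rho)}\le C\|\d_y^jR\|_{L^2(-\rho,\rho)}+C\rho^{1/2}\|\d_y^jR\|_2 .$$
For $U=\cS R_0^\tr$ we deduce that $\int_I\|\d_x^jU\|_{L^2(0,\rho)}^2dt\le C\rho s_j^2$. Since $U(t,0)=0$, we also have, on $(0,\rho)$,
$$\|U\|_2\le\rho\|U_x\|_2,\qquad \|U\|_4^2\le2\|U\|_2^{3/2}\|U_x\|_2^{1/2}.$$
We sum over $\rho=2^{-i}\pi/2$ and use H\"older's inequality in time:
$$\int_IN^2dt\le C\sum_\rho\rho^{-1/2}\min(s_0,\rho s_1)^{3/2}s_1^{1/2}\le Cs_0s_1 .\qedhere$$
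\end{proof}

\subsection{Nonlinear estimates}

Now let $c$ be given by \eqref{cons}, with $\|R\|_*\le M$. By \eqref{emb}, $\sigma\le CM^2$. In \eqref{cx} we have $h+x|h'|\le Cx^{-2}$, and $c_{xx}=h'E+he^\sigma|U|^2$. We apply the Cauchy--Schwarz and Hardy inequalities on $(0,\rho)$, and the bound on $\|U\|_\infty$ on $(\rho,\pi/2)$. This gives
\begin{equation}\label{ell}
\ell(c)\le Ce^{\sigma(\rho)}N(R)^2+C_{\rho,M}.
\end{equation}
The last term is absent when $\rho=\pi/2$. It is essential that the first constant does not depend on $M$.

Let $\bar R$ be a second function, with $\|\bar R\|_\cH\le M$. Set $\Delta=\int\big||U|^2-|\bar U|^2\big|\,dx/x$. Then $|\sigma-\bar\sigma|\le\Delta$ and $|E-\bar E|\le C_Mx\Delta$. For every $\rho>0$,
$$\int\frac{|U-\bar U|^2}x\le\rho N(R-\bar R)^2+\rho^{-1}\|U-\bar U\|_2^2 .$$
We optimize in $\rho$ and bound the cross term by Hardy's inequality, to find
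\begin{equation}\label{Delta}
\|c-\bar c\|_\infty+\|x(c-\bar c)_x\|_\infty\le C_M\Delta\le C_M(1+N(R))\|U-\bar U\|_2 .
\end{equation}

\medskip\noindent
$\bullet$ \emph{Existence.} On a short time interval, the usual iteration preserves a ball of $C(I;\cH)$, by Lemma \ref{linear} and \eqref{ell}. It contracts in $C(I;L^2)$, by \eqref{Pdiff} and \eqref{Delta}. Its limit solves a linear equation with bounded $\ell(c)$, so it belongs to $C(I;\cH)$. By Lemma \ref{linear}, \emph{the solution continues as long as $\cL$ stays bounded}. By \eqref{cx} and the bound $|U|^2\le x\|U_x\|^2_{L^2(0,x)}$, the function $c_y$ is continuous in $(t,y)$.

\medskip\noindent
$\bullet$ \emph{Uniqueness and domain of dependence.} Let $U,\bar U$ solve \eqref{sys}--\eqref{cons}, and set $D=U-\bar U=(d_1,d_2)$. Let $z(t)$ be either $\pi/2$ or the radius of an ingoing ray of $U$. In the derivative of $\int_0^{z}|D|^2$, the terms $qc\,d_1\cdot d_2$ cancel, and the boundary term is $c(2d_1\cdot d_2-|D|^2)\le0$. Since \eqref{cons} only involves integrals from the centre, \eqref{Delta} holds with $\|U-\bar U\|_2$ and its left side restricted to $(0,z)$. With Hardy's inequality, the remaining terms are then $O(\int_0^z|D|^2)$. Hence solutions which initially agree on $(0,z)$ continue to do so.

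\medskip\noindent
$\bullet$ \emph{Small data.} If $\|R(t_0)\|_*=\eps$ is small, then \eqref{ell} with $\rho=\pi/2$, Lemma \ref{linear} and a continuity argument give $\cL\le C\eps^2$ on $[t_0,t_0+1]$. The norm $\|R\|_*$ is thus multiplied by at most $e^{C\eps^2}$ in unit time. This proves the last assertion of Proposition \ref{cauchy}.

\medskip\noindent
$\bullet$ \emph{Stability in $L^2$.} Let $R,\bar R$ be solutions on $I$, with $|I|\le1$, $\|R(t_0)\|_*\le M$ and $\sup_I\|\bar R\|_\cH\le M$. Assume that $\cL\le1$ for $R$. The difference solves \eqref{tr} with the source $(c-\bar c)\bar R_y+P_{c-\bar c}\bar R$. By \eqref{Pdiff}, \eqref{Delta}, Lemma \ref{linear} and Gronwall's lemma,
\begin{equation}\label{stab}
\sup_I\|R-\bar R\|_2+\int_I\big(\|c-\bar c\|_\infty+\|x(c-\bar c)_x\|_\infty\big)dt\le C_M\|(R-\bar R)(t_0)\|_2 .
\end{equation}
The two flows of rays differ by at most a similar amount.

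\medskip
The next lemma says that, over short times, a large regular background does not affect the constants.

\begin{Lem}\label{short}
There are universal constants $C_*$ and $\eps_*\le1$, with $C_*\eps_*^2\le1/4$, such that the following holds. Given $M\ge1$ and $0<\eps\le\eps_*$, there exist $\rho_M>0$ and $\tau_{M,\eps}\in(0,1]$ with this property. Suppose that $R(t_0)=R_1+R_2+V$, where
$$\|R_1\|_\cH+\|V\|_*\le M,\qquad \|R_2\|_*\le\eps,\qquad \eps\|V\|_*\le\eps_* .$$
If the solution exists on $I$, $|I|\le\tau_{M,\eps}$ and $\|V^\tr\|_\cX\le\eps$, then
$$\cL\le C_*\eps^2\qquad\hbox{and}\qquad\sigma(t,\rho_M)\le1\ \hbox{ on }I .$$
\end{Lem}

\begin{proof}
Write $R=R_1(t)+R_2(t)+R_V(t)$, where each term solves the linear equation with the coefficient $c$ of $R$. We keep this notation in the sequel.

Assume that $\cL\le2C_*\eps^2$ on an initial subinterval, with $2C_*\eps_*\le1$. Then $\cL\|V\|_*\le\eps$. Lemma \ref{linear} gives
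$$\|R_1(t)\|_\cH+\|R(t)\|_*\le CM,\qquad \|R_2+R_V\|_\cX\le C\eps,$$
with $C$ independent of $C_*$. Hence $\sigma(t,\rho)\le C\eps^2+CM^2\rho\le1$ if $\eps_*$ and $\rho=\rho_M$ are small. By \eqref{ell}, $\cL\le C\eps^2+C_M|I|$. We take $C_*=C+1$ and $\tau_{M,\eps}$ small, and conclude by continuity.
\end{proof}

\section{Propagation of thin shells}

Fix $\omega\in C_c^\infty((-2,-1);\R^p)$ with $\int\omega=0$ and $\|\omega\|_2+\|\omega'\|_2=1$. The \emph{pulse} of amplitude $\kappa$ and width $\eta$ ahead of $y_0$ is the antiperiodic extension of
$$W(y)=\kappa\,\omega\Big(\frac{y-y_0}\eta\Big).$$
We consider families indexed by a sequence $\eta\to0$, and write $R\simeq R'$ when $\|R-R'\|_*\to0$. Bars refer to a fixed background solution.

\begin{Prop}\label{prop}
There is a universal $\theta_0>0$ with the following property. Suppose that the ray of $\bar R$ issued from $y_0$ crosses the centre at $t_1<\dots<t_k$, with factors $G_j$. Set $\eps_j=\kappa G_j$, and assume that $\sum_{j<k}\eps_j^2\le\theta$, where $0<\theta\le\theta_0$.

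Let $\tau>0$ be small enough, depending on these data, and let $R(0)\simeq\bar R(0)+W$. For small $\eta$, the solution $R$ exists up to $t=t_k-\tau$. At that time,
\begin{equation}\label{arrive}
\|R-\bar R-G_kW^\tr\|_*\le C\theta\eps_k,\qquad \tfrac23\le G_k\d_yX_t\le\tfrac32\ \hbox{ on }[y_0-2\eta,y_0].
\end{equation}
Moreover $X\to\bar X$ uniformly. Outside the windows $[t_j-\tau,t_j+\tau]$, we have $c_y(t,X_t(y_0))\to\bar c_y(t,\bar X_t(y_0))$ in $L^1(dt)$.
\end{Prop}

A pulse leaves a tail behind it when it crosses the centre, so we need a wider class of perturbations. For $s>0$ put
$$|V|_s=s^{-1/2}\|V\|_2+s^{1/2}\|V_y\|_2\ \ge\ 2\|V\|_* .$$
A \emph{shell at $y_*$} is a family $V\in\cH$, supported modulo $\pi$ in intervals which shrink to $y_*$, such that $|V|_\eta$ is bounded. For a shell, $\|V\|_4\to0$ and $\|V\|_1=o(\eta^{1/2})$.

\subsection{Between two crossings}

\begin{Lem}\label{flight}
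Let $R(t_0)\simeq\bar R(t_0)+V$, where $V$ is a shell at $y_*$. Suppose that the background ray $\gamma$ through $(t_0,y_*)$ avoids the centre on $I=[t_0,t_0']$. Then $R$ exists on $I$ for small $\eta$, and
$$R(t_0')\simeq\bar R(t_0')+G(t_0')V^\tr(t_0'),\qquad G(t)=\exp\int_{t_0}^t\bar c_y(s,\gamma(s))\,ds .$$
The flows converge uniformly, and $c_y\to\bar c_y$ in $L^1_tL^\infty_y$ away from the centre. If $V=0$, no assumption on $\gamma$ is needed.
\end{Lem}

\begin{proof}
The conclusion implies that the Jacobian of the flow from time $t_0$ is $1/G+o(1)$ on the support of $V$. Hence $\|GV^\tr\|_*\le G|V|_\eta+o(1)$. We can therefore fix one large $M$ for the whole of $I$, set $\eps=\eps_*/M$, and subdivide so that $|I|\le\tau_{M,\eps}$.

\medskip\noindent
$\bullet$ Apply Lemma \ref{short} with $R_1=\bar R(t_0)$ and $R_2\simeq0$. As long as $\|V^\tr\|_\cX\le\eps$, we have $\cL\le1$. By \eqref{stab}, the flows then converge, so the support of $V^\tr$ stays at a fixed distance $d>0$ from the centre. By \eqref{far}, $\|V^\tr\|_\cX\to0$. By continuity, all this holds on $I$. The convergence of $c_y$ also follows from \eqref{stab}.

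\medskip\noindent
$\bullet$ By Lemma \ref{linear}, $R_2(t)\simeq0$ and $\|R_V(t)\|_2\to0$. Thus $R_1(t)-\bar R(t)$ tends to $0$ in $L^2$. It is bounded in $\cH$, so $R_1(t)\simeq\bar R(t)$.

\medskip\noindent
$\bullet$ The function $GV^\tr$ solves \eqref{tr} up to the error
$$G\big(\bar c_y(t,\gamma)-c_y\big)V^\tr-G(P_c-c_y)V^\tr .$$
The first term is $o(\eta^{1/2})$ in $L^1_tL^2_y$, because $\bar c_y$ is continuous. For the second we use \eqref{K}. Here $\hat\alpha=0$ on $(0,d)$, and $c_x\tan x\le\|c_x\|_\infty+C_M$ by \eqref{cx}. This term is therefore $O(\|V\|_1)=o(\eta^{1/2})$ in the same norm, also when the shell is reflected at infinity. So $R_V-GV^\tr$ is $o(\eta^{1/2})$ in $L^2$. It is $O(\eta^{-1/2})$ in $\cH$, hence $R_V\simeq GV^\tr$.
\end{proof}

The case $V=0$ completes the proof of Proposition \ref{cauchy}.

\subsection{Through the centre}

\begin{Lem}\label{cross}
Let $\eps\le\eps_*$, $M=1+\sup_I\|\bar R\|_\cH$ and $|I|\le\tau_{M,\eps}$. Let $\eta'$ be a fixed positive multiple of $\eta$. Suppose that $R(t_0)\simeq\bar R(t_0)+V$, where $V$ is a shell at $y_*$ with $|V|_{\eta'}\le\eps$. For small $\eta$, the solution exists on $I$, with $\cL\le C_*\eps^2$. The flows converge uniformly, and
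$$R(t_0')\simeq\bar R(t_0')+V^\tr(t_0')+V',\qquad |V'|_{\eta'}\le C\eps^3,$$
where $V'$ is a shell at the image of $y_*$ under the background flow.
\end{Lem}

\begin{proof}
Lemma \ref{short}, with the whole perturbation included in $R_2$, gives existence and the bound on $\cL$. As in the previous proof, the flows converge and $R(t)\simeq\bar R(t)+R_V(t)$. By Lemma \ref{linear}, $Y=(R_V-V^\tr)(t_0')$ satisfies $|Y|_{\eta'}\le C\eps^3$. It remains to localize $Y$.

Let $\psi(t)$ be the composition of $|R_V(t)|$ with the flow from time $t_0$. This flow is bi-Lipschitz with a universal constant. Hence \eqref{P} gives
$$\psi(t)\le|V|+C\int_{t_0}^t\|c_x\|_\infty\cM\psi\,ds,\qquad\hbox{and by iteration}\qquad \psi(t)\le\sum_{j\ge0}\frac{C^j}{j!}\cM^j|V| .$$

Say that a family concentrates at $y_*$ if it is bounded in $L^2$ and tends to $0$ in $L^2$ outside each neighbourhood of $y_*$. Such a family tends to $0$ in $L^1$. Splitting it into its parts near and far from $y_*$, we see that its maximal function also concentrates at $y_*$. After division by $\eta^{1/2}$, the series above converges in $L^2$ uniformly in $\eta$. Therefore $\eta^{-1/2}\psi$ concentrates at $y_*$, and $\eta^{-1/2}Y$ concentrates at its image.

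Let $\chi$ be a cut-off around this point, whose radius is at least $\eta^{1/2}$ and tends to $0$ slowly enough. Then $(1-\chi)Y$ is $o(\eta^{1/2})$ in $L^2$ and $O(\eta^{-1/2})$ in $\cH$. We take $V'=\chi Y$.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}

Define $\tilde G_j$ by \eqref{G} for the background, omitting the windows from the integral. Then $\tilde G_j\to G_j$ as $\tau\to0$. Choose $\tau$ so that the windows are disjoint, $|\tilde G_j/G_j-1|\le\theta$, and Lemma \ref{cross} applies in the $j$-th window with $\eps=8\eps_j$, for each $j<k$.

We show by induction on $j\le k$ that, at time $t=t_j-\tau$,
$$R\simeq\bar R+\tilde G_j\,Z_j\circ X_t^{-1},\qquad |Z_j-W|_\eta\le C_1\kappa\sum_{i<j}\eps_i^2,$$
where $Z_j$ is a shell at $y_0$ and $C_1$ is universal. We also show that
$$\big|\log(\tilde G_j\d_yX_t)\big|\le C_1\sum_{i<j}\eps_i^2+o(1),$$
uniformly on any intervals shrinking to $y_0$.

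For $j=1$, this is Lemma \ref{flight}, with $Z_1=W$. Assume it for some $j<k$, and put $\eta'=\eta/\tilde G_j$. If $C_1\theta_0$ is small, then $|Z_j|_\eta\le2\kappa$ and
$$|\tilde G_jZ_j\circ X_t^{-1}|_{\eta'}\le2\tilde G_j|Z_j|_\eta\le8\eps_j .$$
Lemma \ref{cross} provides $V'$, and shows that $\log\d_yX$ changes by at most $64C_*\eps_j^2$ in the window. Set
$$Z_{j+1}=Z_j+\tilde G_j^{-1}\,V'\circ X_{t_j+\tau}.$$
Then $|Z_{j+1}-Z_j|_\eta\le2\tilde G_j^{-1}|V'|_{\eta'}\le C\kappa\eps_j^2$, with $C$ independent of $C_1$. Lemma \ref{flight} carries both statements to time $t_{j+1}-\tau$. We fix $C_1$, and then $\theta_0$.

The case $j=k$ gives \eqref{arrive}. The convergence statements are contained in the two lemmas. \qed

\section{Construction of a focusing ray}

In this section $y_0$ and $n$ are fixed. We consider solutions whose ray issued from $y_0$ crosses the centre at least $n$ times, and we write $S=\sum_{k\le n}G_k^2$.

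\begin{Prop}\label{focus}
Let $0<\delta\le1/2$, and let $\bar R$ be such a solution, with sum $S$. One can add to $\bar R(0)$ finitely many arbitrarily thin pulses ahead of $y_0$, of total amplitude at most $C_\delta S^{-1/2}$, so that the new ray crosses the centre $n$ times and its factors satisfy
$$S'\ge S,\qquad (G_k')^2\ge(1-\delta)S'\quad\hbox{for some }k\le n .$$
The constant $C_\delta$ depends only on $\delta$.
\end{Prop}

We first compute the effect of a single pulse.

\begin{Lem}\label{gain}
There are universal $c_0,\theta_1>0$ such that the following holds. Let $\eps_k=\kappa G_k$, with $\theta=\sum_{k\le n}\eps_k^2\le\theta_1$. For small $\eta$, the ray issued from $y_0$ in the solution with datum $\bar R(0)+W$ crosses the centre $n$ times. Its factors $G_k'=e^{l_k}G_k$ satisfy, with $l_0=0$,
$$l_k-l_j\ge c_0\sum_{j<i\le k}\eps_i^2-\theta^2,\qquad 0\le j\le k\le n .$$
\end{Lem}

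\begin{proof}
$\bullet$ We first describe the solution in the window $I=[t_k-\tau,t_k+\tau]$. By \eqref{arrive}, the perturbation has norm at most $C\eps_k$ when the window opens. For small $\tau$, Lemma \ref{short} gives existence on $I$, with $\cL\le C\eps_k^2$. By Lemma \ref{linear},
$$R=R_1+G_kW^\tr+R_{\rm err},\qquad \|R_1(t)\|_\cH\le CM,\qquad \|R_{\rm err}\|_\cX\le C\theta\eps_k,$$
where $M$ depends only on $\bar R$. Also $\frac12\le G_k\d_yX_t\le2$ on $[y_0-2\eta,y_0]$ throughout $I$.

Reduce $\tau$ so that $M\tau^{1/2}\le\theta\eps_k$, and so that the background ray stays within $\rho_M/2$ of the centre during $I$. By \eqref{stab}, the new ray crosses the centre once in $I$, and its radius $x(t)$ is less than $\rho_M$. Thus $1\le c\le e^\sigma\le e$ on $(0,x(t))$.

Let $I_-$ and $I_+$ be the parts of $I$ before and after this crossing. Introduce the seminorms
$$Q_\pm(Z)^2=\int_{I_\pm}h(x(t))\int_0^{x(t)}e^\sigma|\cS Z|^2\,dx\,dt\ \le\ C\int_IN(Z)^2dt .$$
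By \eqref{cx}, the integral of $c_y$ along the ray is $Q_-(R)^2$ on $I_-$, and $-Q_+(R)^2$ on $I_+$. The bounds above give
\begin{equation}\label{Q}
|Q_\pm(R)-Q_\pm(G_kW^\tr)|\le C\theta\eps_k .
\end{equation}

\noindent
$\bullet$ Translate $y$ by a multiple of $\pi$, so that the crossing takes place at $y=0$. The pulse always lies to the left of the ray. On $I_+$ the ray is at $-x(t)$, so $W^\tr$ vanishes on $[-x(t),x(t)]$. There $|\cS W^\tr|\le Cx\|W^\tr\|_1$, and $Q_+(G_kW^\tr)\to0$. By \eqref{Q},
$$Q_+(R)^2\le C\theta^2\eps_k^2 .$$

\noindent
$\bullet$ Put $\eta'=\eta/G_k$. In $I_-$, the ray spends a time at least $\eta'$ in the range $4\eta'\le x(t)\le8\eta'$. During this time $V=G_kW^\tr$ is supported in $(0,x(t))$, modulo $\pi$. On that interval the second component of $\cS V$ is $V/2+O(\eta^2)$. Moreover
$$\|V\|_2^2\ge\tfrac12\|\omega\|_2^2\,\eps_k^2\eta',\qquad h(x(t))\ge(128\,\eta'^2)^{-1}.$$
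Hence $Q_-(G_kW^\tr)\ge\eps_k/C$. For $\theta_1$ small, \eqref{Q} gives $Q_-(R)^2\ge c_0\eps_k^2$.

\medskip\noindent
$\bullet$ We now add up in \eqref{G}. Outside the windows, the integrand converges in $L^1$ to that of the background. The windows contribute at most $\theta^3$ in absolute value to the background integral, if $\tau$ is small. The outgoing parts contribute at least $-C\theta^3$ in total. Thus $l_k-l_j\ge c_0\sum_{j<i\le k}\eps_i^2-C\theta^3$ for small $\eta$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{focus}]
Fix $\theta\le\theta_1$, small in terms of $\delta$ only. Put $p_k=G_k^2/S$. If $\max p_k\ge1-\delta$, we stop. Otherwise we apply Lemma \ref{gain} with $\kappa=(\theta/S)^{1/2}$, so that $\eps_k^2=\theta p_k$. Since $\sum_{i\le k}p_ip_k\ge\frac12$,
$$\frac{S'}S=\sum_kp_ke^{2l_k}\ge e^{-2\theta^2}(1+c_0\theta)\ge1+\frac{c_0\theta}2 .$$
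Next, $\sum_{k<i}p_kp_i=\frac12(1-\sum p_k^2)\ge\delta/2$, and $e^{-2z}\le1-z$ for $0\le z\le\frac12$. Therefore
$$\frac{p_n}{p_n'}=\sum_kp_ke^{-2(l_n-l_k)}\le e^{2\theta^2}\Big(1-\frac{c_0\theta\delta}2\Big)\le1-\frac{c_0\theta\delta}4 .$$
We repeat the operation with the new solution as background. This changes the admissible width $\eta$, but not $\theta$ or $c_0$. Since $p_n\le1$, the process stops after finitely many steps. The total amplitude is at most $(\theta/S)^{1/2}\sum_{i\ge0}(1+c_0\theta/2)^{-i/2}$.
\end{proof}

\section{Formation of a trapped sphere}

\begin{Prop}\label{last}
There are universal constants $\Gamma\ge1$ and $\delta\in(0,1/2]$ with the following property. Suppose that the ray of $\bar R$ issued from $y_0$ satisfies $\sum_{j<k}G_j^2\le2\delta G_k^2$. Let $W$ have amplitude $\kappa=\Gamma/G_k$, and let $R(0)\simeq\bar R(0)+W$. Then, for small $\eta$, the datum $\cS R(0)$ collapses before time $t_k$.
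\end{Prop}

We use Christodoulou's criterion \cite{C91}. The appendix proves it in the presence of the cosmological constant. Here $f=1+r^2-2m/r$, which equals $(1+r^2)A$ in the region covered by $(t,x)$.

\begin{Lem}\label{crit}
Consider characteristic data on an ingoing ray and an outgoing segment issued from the same sphere. Assume that $f>0$ and $m\ge0$ on both, that $r$ decreases to $0$ along the ray, and that $r$ increases along the segment. Let $(r_1,m_1)$ and $(r_2,m_2)$ be the values at the ends of the segment. If, for some $D$,
$$r_2-r_1\le D\le\frac{r_2}2\le\frac12,\qquad m_2-m_1>2D\Big(1+\log\frac{r_2}{2D}\Big),$$
then the future development of these data contains a trapped sphere.
\end{Lem}

\subsection{Proof of Proposition \ref{last}}

Let $\Gamma$ be large, and set $\eps=\eps_*/\Gamma$, $L=\Gamma^9$ and $\eta'=\eta/G_k$. We apply Proposition \ref{prop} with $\theta=2\delta\Gamma^2$. If $\delta$ is small in terms of $\Gamma$, then at time $t_0=t_k-\tau$ we have
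$$R=\bar R+R_2+V,\qquad \|R_2\|_*\le\eps/2,\qquad V=G_kW^\tr,\qquad \|V\|_*\le\Gamma .$$
Fix $M$ as in Lemma \ref{short}, and take $2\tau\le\tau_{M,\eps}$. We again place the crossing at $y=0$. Let $z(t)$ be the position of the ray issued from $y_0-2\eta$, which is the front of the pulse. Since $\bar c=1$ at the centre, $0<z(t_0)<2\tau$ if $\tau$, and then $\eta$, are small.

\medskip\noindent
$\bullet$ \emph{The front reaches the radius $L\eta'$.} As long as $\|V^\tr\|_\cX\le\eps$ and $t\le t_0+2\tau$, Lemma \ref{short} applies. In particular $\frac12\le G_k\d_yX_t\le2$ on the pulse. Thus $\|V^\tr\|_2\le C\Gamma\eta'^{1/2}$ and $\|V^\tr\|_4\le C\Gamma\eta'^{1/4}$. Since $\dot z\le-1$, \eqref{far} gives, as long as $z\ge L\eta'$,
$$\|V^\tr\|_\cX\le C\Gamma L^{-1/4}\le\eps/2$$
for large $\Gamma$. By continuity, the solution exists until $z=L\eta'$, with $\cL\le C_*\eps^2$ and $\sigma(t,\rho_M)\le1$.

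\medskip\noindent
$\bullet$ \emph{The pulse is thin and heavy.} Consider the outgoing ray which leaves the front when $z=2L\eta'$. Follow it until it meets the ray issued from $y_0-\eta$. This takes a time at most $\eta'$, so the segment lies in the region just constructed. If we parametrize it by the label $y$ of the rays that it meets, then $dx=\frac12\d_yX\,dy$. Consequently
$$r_2-r_1\le2\eta',\qquad 2L\eta'\le r_2\le3L\eta',\qquad \int|V^\tr|^2dx\ge\tfrac14\|\omega\|_2^2\,\Gamma^2\eta' .$$

On the segment, $|\cS R_1|\le C_Mx^{1/2}\to0$. By Lemma \ref{linear} and \eqref{emb}, $\cS(R-R_1-V^\tr)$ is bounded by $C\eps$. The contribution of $V^\tr$ to $a+b$ is $V^\tr+O(\Gamma/L)+o(1)$. Hence $|a+b-V^\tr|\le C$. As $A\ge1/e$, \eqref{mass} gives, for large $\Gamma$,
$$m_2-m_1=\frac12\int A|a+b|^2dx\ge\frac{\Gamma^2\eta'}C .$$
We now fix $\Gamma$ so large that $\Gamma^2/C>4(1+9\log\Gamma)$. The inequalities of Lemma \ref{crit} then hold with $D=2\eta'$.

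\medskip\noindent
$\bullet$ \emph{The interior of the front is regular.} Let $\chi$ be a fixed smooth antiperiodic function, supported in $(1,\pi/2)$ modulo $\pi$, with $\int_0^\pi\chi=1$. Let $R^\flat$ be the solution with
$$R^\flat(t_0)=R(t_0)-V+\chi\int_0^\pi V .$$
Its datum differs from $\bar R(t_0)$ by at most $\eps$ in the norm $\|\cdot\|_*$. By Lemma \ref{short}, it exists on $[t_0,t_0+2\tau]$. By construction, $\cS R^\flat(t_0)=\cS R(t_0)$ on $(0,z(t_0))$. The two solutions therefore agree inside the front, and $\cS R^\flat$ continues this region until the front reaches the centre.

\medskip
We apply Lemma \ref{crit} to the front and the outgoing segment. It yields a trapped sphere in a Cauchy development of the slice $t=t_0$. If $R$ were global, the ingoing rays from the segment and the outgoing rays from the front would meet within the region covered by $(t,x)$. By uniqueness for the characteristic problem, this region would contain the trapped sphere, which is impossible. Hence the lifespan is finite. \qed

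\subsection{Proof of Theorem \ref{main}}

Lift $U_0$ to $\cH$ by the right inverse of $\cS$. Since $\cL$ depends only on $U$, the lifted solution has the same lifespan. Lemma \ref{average} gives $y_0$ with $S\ge n/2$.

Let $\Gamma,\delta$ be as in Proposition \ref{last}. By Proposition \ref{focus}, pulses of total amplitude at most $Cn^{-1/2}$ produce a solution $\bar R$ and an index $k\le n$ such that
$$G_k^2\ge n/4,\qquad \sum_{j<k}G_j^2\le2\delta G_k^2 .$$
We add a last pulse $W$, of amplitude $\Gamma/G_k\le2\Gamma n^{-1/2}$.

For small $\eta$, all data within $\|\cdot\|_*$-distance $\eta$ of $\bar R(0)+W$ collapse before time $t_k<n\pi$. Otherwise, a sequence of exceptions would contradict Proposition \ref{last}. The image of this ball by $\cS$ is a neighbourhood in $H$, because $\cS$ has a bounded right inverse.

Let $U_1$ be the image by $\cS$ of the sum of all the pulses. Each pulse $W$ has zero mean, and $y_0\notin\frac\pi2\Z$. Hence $\cS W$ is smooth and supported within $2\eta$ of the radius ${\rm dist}(y_0,\pi\Z)$. For small $\eta$ it satisfies $\|\cS W\|_*+\|(\cS W)'\|_1\le C\kappa$. Summing the amplitudes ends the proof. \qed

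\section{Conclusion}

At the scale-invariant level, the instability of confined spherical scalar waves does not depend on a resonant spectrum. It comes from the repeated return of light rays to a regular centre, and the time scale $\eps^{-2}$ suffices near every solution.

Two questions are left open.
\begin{itemize}
\item The widths of our pulses depend on the background, and we give no lower bound for them. Islands of stability may still exist in norms of higher regularity, as argued in \cite{DHMS}. Corollary \ref{cor} shows that they have empty interior for $\|\cdot\|_*$.
\item We prove that an open dense set of data has finite lifespan, and that trapped spheres form near every globally regular datum. We do not describe the breakdown of the other data with finite lifespan. This would require an analogue of the cosmic censorship theorem of \cite{C99}.
\end{itemize}

\appendix
\section{Appendix: the trapping criterion}

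We prove Lemma \ref{crit}, following \cite{C91}. Take null coordinates in which the ingoing ray is $v=v_1$, $u\ge u_0$, and the segment is $u=u_0$, $v_1\le v\le v_2$. Write
$$g=4\varkappa\nu\,du\,dv+r^2g_{S^2},\qquad \nu=r_u<0,\qquad \lambda=r_v=\varkappa f,\qquad \xi=r\phi_v,\qquad \zeta=r\phi_u ,$$
with $\varkappa>0$. In our units, the equations are (see \cite[Section 2]{HS})
$$\varkappa_u=\frac{\varkappa|\zeta|^2}{r\nu},\qquad \nu_v=\lambda_u=2\varkappa\nu\Big(\frac m{r^2}+r\Big),\qquad m_v=\frac{|\xi|^2}{2\varkappa},\qquad m_u=\frac{f|\zeta|^2}{2\nu},$$
$$\xi_u=-\frac\lambda r\zeta,\qquad \zeta_v=-\frac\nu r\xi .$$
Away from $r=0$, this system is solved locally, with continuous unknowns, by Picard iteration. It is regular at $f=0$.

Let $r_i(u),m_i(u)$ denote the values at $v=v_i$. Suppose that $\lambda>0$ and $r_2\ge2D$ up to some value of $u$. Since $m_v\ge0$, we have $m\ge0$ and $\lambda_u<0$. Hence $r_2-r_1\le D$ and $D\le r\le1$, and $0<f\le2$. It follows in turn that $m$, $\varkappa$, $\lambda$ and $\log|\nu|$ are bounded. The pair $(\xi,\zeta)$ solves a linear system with bounded coefficients, so it is bounded, and so is $\log\varkappa$. The solution therefore continues until $\lambda$ vanishes or $r_2=2D$.

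In this region, $k=-\nu/f$ satisfies $k_v=k|\xi|^2/(r\lambda)$, and $m_u=-|\zeta|^2/(2k)$. Thus
$$-2m_{uv}\le\frac1{kr}\Big(2|\nu||\zeta||\xi|-\frac{|\zeta|^2|\xi|^2}\lambda\Big)\le\frac{\nu^2\lambda}{kr}=\frac{|\nu|f\lambda}r .$$
As $|\nu|$ increases with $v$ and $f\le2$, an integration in $v$ gives
$$\frac d{du}(m_2-m_1)\ge\frac{dr_2}{du}\log\frac{r_2}{r_1}\ge\frac{2D}{r_2}\frac{dr_2}{du}.$$
If $r_2$ reached $2D$ with $\lambda>0$ everywhere, the hypothesis would give $m_2>2D$ there. But $f>0$ forces $m_2<r_2=2D$. Hence $\lambda$ vanishes at some first value of $u$. At such a point $\lambda_u<0$, so slightly later both $r_u$ and $r_v$ are negative. \qed

\end{document}
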